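\documentclass[a4paper,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=*,label=(\roman*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Dy}{\mathcal{D}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\Qu}{\mathcal{Q}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\tc}{\,:\,}

\title{Hilbert transforms along one-variable vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hilbert transform along the planar vector field $(1,u(x))$, where $u$ is an arbitrary measurable function, is bounded on $L^p(\RR^2)$ for all $p \in (1,\infty)$, uniformly in $u$. Bateman and Thiele obtained this for $p>3/2$ and left the remaining range open. We regard the transform as an operator-valued Fourier multiplier in the second variable, and deduce the R-boundedness of its dyadic pieces from two-weight $L^2$ estimates. The new point is that the weights come from a square function along the field, rather than from a Kakeya-type covering lemma. This square function is itself covered by the argument, which can therefore be iterated down to $p=1$.
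\end{abstract}

\maketitle

\section{Introduction}

Let $u : \RR \to \RR$ be measurable. The Hilbert transform along the vector field $(x,y) \mapsto (1,u(x))$ is defined, for Schwartz functions $f$ on $\RR^2$, by
\[
\Hil_u f(x,y) = \mathrm{p.v.} \int_\RR f(x-t,y-u(x)t) \,\frac{dt}{t}.
\]
The integral is not truncated, and no regularity is required of $u$. Our main result is the following.

\begin{thm}\label{thm:main}
For every $p \in (1,\infty)$ there is a constant $C_p$ such that
\[
\|\Hil_u f\|_{L^p(\RR^2)} \leq C_p \|f\|_{L^p(\RR^2)}
\]
for all measurable $u : \RR \to \RR$ and all Schwartz functions $f$.
\end{thm}

The example $u=0$ shows that this range of $p$ cannot be enlarged. For $p=2$ the statement is equivalent to Carleson's theorem \cite{C} in its maximal form. For $p \in (3/2,\infty)$ it is the main theorem of Bateman and Thiele \cite{BT}, which we shall quote when $p>2$. What we add is the range $1<p\leq 3/2$, left open in \cite{BT}. Our proof covers all $p \in (1,2]$ and does not rely on the results of \cite{C,BT}.

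One-variable fields are a basic test case for Stein's problem on Hilbert transforms along vector fields, for which we refer to \cite{LL2}. They were studied under regularity assumptions in \cite{CSWW}. Lacey and Li \cite{LL1} proved $L^p$ bounds for $p>2$, for arbitrary measurable fields, when the spectrum of $f$ lies in a single annulus. For one-variable fields, Bateman \cite{B} obtained single annulus bounds for all $p>1$, so the restriction $p>3/2$ arises only when the annuli are summed. The same restriction appears in Guo's extension \cite{G} of \cite{BT} to fields that are constant along Lipschitz curves; see also \cite{DGTZ}. The full range is known if the lines are replaced by curves $(t,u(x)|t|^\alpha)$ with $\alpha>0$, $\alpha \neq 1$ \cite{GHLR}. We know of no earlier bound for $\Hil_u$ with $p \leq 3/2$ and general $u$, although our knowledge of the most recent preprints on this subject may be incomplete.

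Theorem \ref{thm:main} is proved together with an estimate for a square function. Let $\Dy$ be the set of dyadic intervals of $\RR$. For $I \in \Dy$, let $h_I = \chi_{I^+}-\chi_{I^-}$, where $I^-$ and $I^+$ are the left and right halves of $I$. Set
\[
S_u f(x,y) = \Biggl( \sum_{I \in \Dy,\, I \ni x} \biggl| \frac{1}{|I|} \int_I f(x',y+u(x)(x'-x)) \, h_I(x') \,dx' \biggr|^2 \Biggr)^{1/2}.
\]

\begin{thm}\label{thm:square}
For every $p \in (1,2]$, the operator $S_u$ is bounded on $L^p(\RR^2)$, with a bound independent of $u$.
\end{thm}

\subsection*{Proof strategy}
We take the operator-valued viewpoint from Martini's work \cite{M} on Riesz transforms on $ax+b$ groups, which was developed further in \cite{MP,LM}. There, an operator that escapes Calder\'on--Zygmund theory, but commutes with translations in some of the variables, is treated as an operator-valued Fourier multiplier. The multiplier theorem of \cite{StW} turns its $L^p$-boundedness into an R-boundedness property, and the latter is obtained from weighted $L^2$ estimates.

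The operator $\Hil_u$ commutes with translations in $y$, and its symbol is the linearised Carleson operator
\[
\mathbf{M}(\eta) g(x) = \mathrm{p.v.}\int_\RR g(x-t) \, e^{-i\eta u(x) t} \,\frac{dt}{t}.
\]
By \cite{HY}, the operators $\mathbf{M}(\eta)$ are uniformly bounded on $L^2(w)$ for each $w \in A_2(\RR)$. This is one of the hypotheses of \cite[Proposition 5.1]{M}. The other one, concerning $\eta\partial_\eta \mathbf{M}(\eta)$, fails. We therefore work with the dyadic pieces of the multiplier rather than with its values, and our weights have to depend on both variables.

These weights are characteristic functions. Given sets $H$ and $G_0$ with $|H| \ll |G_0|$, one looks for a large subset $G \subseteq G_0$ such that every dyadic piece maps $L^2(H)$ to $L^2(G)$ with norm $O((|H|/|G_0|)^\gamma)$. For $\Hil_u$, this reduction is due to Bateman and Thiele, who find $G$ by means of a covering lemma for parallelograms. Their range $p>3/2$ corresponds to $\gamma<1/6$, whereas Theorem \ref{thm:main} requires all $\gamma<1/2$.

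We define $G$ instead by removing the set where the vertical maximal function of $S_u \chi_H + \chi_H$ is large. A martingale with a small square function is very unlikely to descend from a large value to a small one. It follows that a segment on which $H$ is dense contains very few points of $G$ at which the field is nearly parallel to it. We show that this suffices for the two-weight estimate. Hence, if $S_u$ is bounded on $L^q$, then any $\gamma<1/(2q)$ is admissible, and both $\Hil_u$ and $S_u$ are bounded on $L^p$ for $1/2 \leq 1/p<1/2+1/(2q)$. Iteration concludes the proof. This kind of bootstrap goes back to Nagel, Stein and Wainger \cite{NSW}.

In Section \ref{s:model} we pass to a dyadic model by Petermichl's averaging method \cite{P}. Section \ref{s:oned} contains three one-dimensional estimates, one of which rests on the sub-Gaussian inequality of Chang, Wilson and Wolff \cite{CWW}. The two-weight estimate for a single annulus is proved in Section \ref{s:annulus}, through a decomposition into trees modelled on Fefferman's \cite{F}. In Section \ref{s:square} we construct $G$ and carry out the iteration.

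\subsection*{Some open questions}
Our argument controls averages along the field only one frequency at a time. In particular, it does not prove $L^p$ bounds for the maximal averaging operator along $(1,u(x))$. It would also be natural to look for the full range of $p$ in the setting of \cite{G}, and for fields $(1,u(x))$ with $u : \RR \to \RR^n$.

\subsection*{Notation}
The expression $A \lesssim B$ means $A \leq CB$, where $C$ may depend on the exponents and on $\epsilon$, but never on $u$ or on the sets and model operators under consideration. Sets and functions, including $u$, are assumed to be Borel. The parent of $I \in \Dy$ is $\hat I$, and $\av{g}_I = |I|^{-1}\int_I g$. We denote by $M$ the dyadic maximal operator on $\RR$, and by $M_y$ the centred Hardy--Littlewood maximal operator in the variable $y$. Convolutions of functions on $\RR^2$ with functions on $\RR$ are taken in $y$. Finally, $f^\flat(x) = \|f(x,\cdot)\|_{L^2(\RR)}$.

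\section{Reduction to a dyadic model}\label{s:model}

For $z=(x,y)$, $s \in \RR$ and $x \in I \in \Dy$, let
\[
A_I^s f(z) = \av{f(\cdot,y+s(\cdot-x))}_I, \qquad \Delta_I^s f(z) = \av{f(\cdot,y+s(\cdot-x)) \, h_I}_I .
\]
We omit the superscript when $s=u(x)$. By Minkowski's inequality, for $r \geq 1$,
\begin{equation}\label{eq:minkowski}
\|A_I^s f(x,\cdot)\|_r, \ \|\Delta_I^s f(x,\cdot)\|_r \leq \frac{1}{|I|}\int_I \|f(x',\cdot)\|_r \,dx'.
\end{equation}

Let $\Dy_N = \{ I \in \Dy \tc 2^{-N} \leq |I| \leq 2^N\}$. A \emph{model operator} is an operator of the form
\begin{equation}\label{eq:model}
Tf(z) = \sum_{I \in \Dy_N,\, I \ni x} \Delta_I f(z) \, a_I(x),
\end{equation}
where each $a_I : \RR \to \ell^2(\ZZ)$ is supported in $I$, is constant on the four quarters of $I$, has integral zero, and satisfies $|a_I| \leq 1$. By \eqref{eq:minkowski}, $T$ is bounded on every $L^p$, with a bound that a priori depends on $N$. It also commutes with convolutions in $y$.

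\begin{prp}\label{prp:model}
For $p \in (1,2]$, all model operators satisfy $\|Tf\|_p \lesssim \|f\|_p$.
\end{prp}

We first explain why this implies our main results.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:square}]
Let $(e_n)_{n\in\ZZ}$ be the standard basis of $\ell^2(\ZZ)$. If $a_I = h_I e_{\log_2|I|}$, then $|Tf|$ increases to $S_u f$ as $N \to \infty$. This gives Theorem \ref{thm:square}.

For Theorem \ref{thm:main} we may assume $p \leq 2$, by \cite{BT}. For $r \in [1,2)$ and $t \in \RR$, define $T^{r,t}$ by \eqref{eq:model}, with $\Dy_N$ replaced by $\{t+rI \tc I \in \Dy_N\}$ and with $a_I = h_{I^+}-h_{I^-}$. An affine change of the variable $x$ turns $T^{r,t}$ into a model operator, so these operators are uniformly bounded on $L^p$. Let
\[
\gamma(v) = \int_\RR a_{[0,1)}(x+v) \, h_{[0,1)}(x) \,dx.
\]
The function $\gamma$ is odd, bounded and compactly supported, and $\int_0^\infty \gamma = 1/8$. Averaging in $t$ and $r$ gives
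\[
\int_1^2 \frac{1}{2^N r} \int_0^{2^N r} T^{r,t} f(z) \,dt \,\frac{dr}{r} = \int_\RR K_N(v) \, f(x-v,y-u(x)v) \,dv,
\]
where $K_N(v) = \int_{2^{-N}}^{2^{N+1}} \gamma(v/\rho) \rho^{-2} \,d\rho$. The kernels $K_N$ are odd, $|K_N(v)| \lesssim 1/|v|$, and $K_N(v) \to 1/(8v)$ for $v \neq 0$. For Schwartz $f$, the right-hand side therefore tends to $\Hil_u f(z)/8$, and Fatou's lemma concludes the proof.
\end{proof}

Fix a Schwartz function $\psi$ on $\RR$ such that $\hat\psi$ is real, is supported in $\{1/2 \leq |\eta| \leq 2\}$, and satisfies $\sum_{k \in \ZZ} \hat\psi(2^{-k}\eta)^2 = 1$ for $\eta \neq 0$. Let $P_k f = (2^k\psi(2^k\cdot)) * f$ and $P = P_0$. Since $P_k^2 T f = TP_k(P_k f)$, Littlewood--Paley theory in the variable $y$ shows that $\|Tf\|_p \lesssim \|f\|_p$ follows from the R-boundedness estimate
\begin{equation}\label{eq:Rbd}
\biggl\| \Bigl( \sum_k |TP_k f_k|^2 \Bigr)^{1/2} \biggr\|_p \lesssim \biggl\| \Bigl( \sum_k |f_k|^2 \Bigr)^{1/2} \biggr\|_p .
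\end{equation}
The remainder of the paper is devoted to \eqref{eq:Rbd}.

\section{Three one-dimensional estimates}\label{s:oned}

We begin with a standard weighted estimate for martingales.

\begin{lem}\label{lem:weighted}
Let $\Tr \subseteq \Dy$ be finite, and let $v \geq 0$ satisfy $\av{v}_I \leq \alpha$ for all $I \in \Tr$.
\begin{enumerate}
\item\label{en:w_max} If the $a_I$ are as in \eqref{eq:model} and the $c_I$ are scalars, then
\[
\int_\RR \sup_{r \leq R} \biggl| \sum_{I \in \Tr,\ r \leq |I| \leq R} c_I a_I(x) \biggr|^2 v(x) \,dx \lesssim \alpha \sum_{I \in \Tr} |I| \, |c_I|^2 .
\]
\item\label{en:w_dual} If $|g|^2 \leq v\phi$ with $0 \leq \phi \in L^1(\RR)$, then $\sum_{I \in \Tr} |I| \, |\av{gh_I}_I|^2 \lesssim \alpha \int_\RR \phi$.
\end{enumerate}
\end{lem}
\begin{proof}
By splitting $\Tr$, we may assume that $\log_2|I|$ has a fixed parity. The sums over $|I| \geq r$ then form a martingale as $r$ decreases. Let $\Sigma^*$ be its maximal function, so the supremum in \ref{en:w_max} is at most $4(\Sigma^*)^2$. For $t>0$, the set $\{\Sigma^*>t\}$ is a disjoint union of quarters of intervals of $\Tr$. Hence $\int_{\{\Sigma^*>t\}} v \leq 4\alpha |\{\Sigma^*>t\}|$, and \ref{en:w_max} follows from Doob's inequality and orthogonality.

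For \ref{en:w_dual}, take $c_I = \overline{\av{gh_I}_I}$. Then $\sum |I| |c_I|^2 = \int g \sum c_I h_I$, and it suffices to apply the Cauchy--Schwarz inequality and \ref{en:w_max}.
\end{proof}

The next lemma is our substitute for a covering argument. It is important that the interval $I$ in the statement may depend on $x$.

\begin{lem}\label{lem:descent}
Let $g \geq 0$ be bounded on $J \in \Dy$, and let $0<2\lambda<\sigma$. Let $\Omega$ be the set of the $x \in J$ such that $g(x) \leq \lambda$ and, for some $I \in \Dy$ with $x \in I \subseteq J$,
\[
\av{g}_I \geq \sigma, \qquad \sum_{I' \tc x \in I' \subseteq I} \av{gh_{I'}}_{I'}^2 \leq \lambda^2 .
\]
Then $|\Omega| \lesssim e^{-\sigma/(2\lambda)} |J|$.
\end{lem}
\begin{proof}
Write $d_I = \av{gh_I}_I$, so that $\av{g}_{I^\pm} = \av{g}_I \pm d_I$. For a dyadic $Q \subseteq J$, let
\[
\Omega_Q = \Bigl\{ x \in Q \tc g(x) \leq \lambda, \ \sum_{I' \tc x \in I' \subseteq Q} d_{I'}^2 \leq \lambda^2 \Bigr\},
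\]
and let $Q_n(x)$ be the dyadic interval of length $2^{-n}|Q|$ containing $x \in Q$. As in \cite{CWW}, the inequality $\cosh t \leq e^{t^2/2}$ shows that
\[
\exp\biggl( \frac{\av{g}_Q - \av{g}_{Q_n(x)}}{\lambda} - \frac{1}{2\lambda^2} \sum_{i<n} d_{Q_i(x)}^2 \biggr)
\]
has mean at most $1$ on $Q$. Letting $n \to \infty$, we obtain from Fatou's lemma that
\begin{equation}\label{eq:cww}
|\Omega_Q| \leq \exp(3/2-\av{g}_Q/\lambda) \, |Q|.
\end{equation}

Let $x \in \Omega$ be a Lebesgue point of $g$, and let $I$ be as in the statement. There is a largest dyadic $Q$ with $x \in Q \subseteq I$ and $\av{g}_Q \leq \sigma/2$. Then $\hat Q \subseteq I$, so $\av{g}_Q \geq \av{g}_{\hat Q} - \lambda \geq \sigma/2-\lambda$. Moreover $x \in \Omega_Q$. Let $\Qu$ be the family of all intervals $Q$ obtained in this way. By \eqref{eq:cww}, it remains to show that $\sum_{Q \in \Qu} |Q| \leq 2|J|$.

Suppose that $Q' \subsetneq Q$ both belong to $\Qu$, and that $Q'$ arises from the interval $I'$. The maximality of $Q'$ rules out $Q \subseteq I'$, so $Q' \subseteq I' \subsetneq Q$. The dyadic subintervals of $Q$ on which $g$ has mean at least $\sigma$ cover at most half of $Q$. Thus the sets $Q \setminus \bigcup \{Q' \in \Qu \tc Q' \subsetneq Q\}$, which are pairwise disjoint, have measure at least $|Q|/2$.
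\end{proof}

The last estimate is a Carleson embedding with a gain coming from oscillation. It is a variant of Fefferman's estimate for antichains \cite{F}.

\begin{lem}\label{lem:gain}
Let $(Z,\mu)$ be a finite measure space. Let $I_\zeta \in \Dy$, $s_\zeta \in \RR$ and $b_\zeta \in \{\chi_{I_\zeta},h_{I_\zeta}\}$ depend measurably on $\zeta \in Z$. Assume that, for some $\beta>0$ and all $J \in \Dy$, $s \in \RR$ and $K \geq 1$,
\begin{align}
\mu\{\zeta \tc I_\zeta \subseteq J\} &\leq |J|, \label{eq:carl1}\\
\mu\{\zeta \tc I_\zeta \subseteq J, \ |s_\zeta-s| \, |I_\zeta| \leq K\} &\leq K^3 \beta |J|. \label{eq:carl2}
\end{align}
Then, for $f \in L^2(\RR^2)$ and $F=Pf$,
\[
\int_Z \int_\RR \biggl| \frac{1}{|I_\zeta|} \int_{I_\zeta} F(x,y+s_\zeta x) \, b_\zeta(x) \,dx \biggr|^2 dy \,d\mu(\zeta) \lesssim \beta^{1/6} \|f\|_2^2 .
\]
\end{lem}
\begin{proof}
In view of \eqref{eq:carl1}, we may assume $\beta \leq 1$. For $1/2 \leq |\eta| \leq 2$, set $e_\zeta(x) = |I_\zeta|^{-1} b_\zeta(x) e^{i\eta s_\zeta x}$. By Plancherel's theorem in $y$ and duality, it is enough to prove that
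\begin{equation}\label{eq:TT}
\biggl\| \int_Z \phi(\zeta) e_\zeta \,d\mu(\zeta) \biggr\|_{L^2(\RR)}^2 \lesssim \beta^{1/6} \|\phi\|_{L^2(\mu)}^2 .
\end{equation}
If $I_{\zeta'} \subseteq I_\zeta$, then $b_\zeta b_{\zeta'}$ is supported in $I_{\zeta'}$ and is constant on its halves, so
\[
|\langle e_\zeta,e_{\zeta'} \rangle| \lesssim |I_\zeta|^{-1} \min\{1,(|s_\zeta-s_{\zeta'}| \, |I_{\zeta'}|)^{-1}\}.
\]
Define
\[
\mathfrak{M}\phi(\zeta) = \sup_{J \in \Dy,\, J \supseteq I_\zeta} \frac{1}{|J|} \int_{\{\zeta' \tc I_{\zeta'} \subseteq J\}} |\phi| \,d\mu .
\]
By \eqref{eq:carl1}, $\mathfrak{M}$ is bounded on $L^\infty(\mu)$ and, as one sees by selecting maximal intervals, it is of weak type $(1,1)$. Now expand the left-hand side of \eqref{eq:TT}, use symmetry to reduce to $I_{\zeta'} \subseteq I_\zeta$, and distinguish whether or not $|s_\zeta-s_{\zeta'}| \, |I_{\zeta'}|>K$. By H\"older's inequality and \eqref{eq:carl2}, the result is at most a constant times
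\[
\int_Z |\phi| \left[ K^{-1} \mathfrak{M}\phi + (K^3\beta)^{1/3} \bigl(\mathfrak{M}(|\phi|^{3/2})\bigr)^{2/3} \right] d\mu \lesssim (K^{-1}+K\beta^{1/3}) \|\phi\|_{L^2(\mu)}^2 .
\]
Take $K=\beta^{-1/6}$.
\end{proof}

\section{Analysis of a single annulus}\label{s:annulus}

Throughout this section, $T$ is a fixed model operator. Let $\Phi(y) = \pi^{-1}(1+y^2)^{-1}$. Then $|\psi| \lesssim \Phi$ and $\Phi(y+t) \leq 2(1+t^2)\Phi(y)$. Consequently, for $\phi \geq 0$ and $x \in I$,
\begin{equation}\label{eq:peetre}
A_I^s(\Phi*\phi)(x,y) \leq 2(1+|s-s'|^2|I|^2) \, A_I^{s'}(\Phi*\phi)(x,y).
\end{equation}
The following condition plays the role of a two-weight $A_2$ condition.

\begin{dfn}\label{dfn:sep}
Let $G,H \subseteq \RR^2$, $\sigma \in (0,1/2]$ and $w=\Phi*\chi_H$. For $s,b \in \RR$ and $J \in \Dy$, let $X(J,s,b)$ be the set of the $x \in J$ such that $z=(x,sx+b)$ belongs to $G$ and, for some $I \in \Dy$,
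\begin{equation}\label{eq:witness}
x \in I \subseteq J, \qquad |u(x)-s| \, |I| \leq \sigma^{-100}, \qquad A_I w(z)>\sigma .
\end{equation}
The pair $(G,H)$ is \emph{$\sigma$-separated} if $|X(J,s,b)| \leq \sigma^{100}|J|$ for all $J,s,b$.
\end{dfn}

\begin{prp}\label{prp:annulus}
For all $f \in L^2(\RR^2)$, we have $\|TPf\|_2 \lesssim \|f\|_2$. Moreover, if $(G,H)$ is $\sigma$-separated, then, for all $\epsilon>0$,
\[
\|\chi_G TP(\chi_H f)\|_2 \lesssim \sigma^{1/2-\epsilon} \|f\|_2 .
\]
\end{prp}

We shall first prove these bounds with the output restricted to $E' \times \RR$, where $E'$ is a large subset of a given set $E \subseteq \RR$ with $0<|E|<\infty$. The next lemma encodes the distribution of $u$ on $E$ in a monotone family of measures.

\begin{lem}\label{lem:measures}
There are finite positive measures $\Lambda_I$ on $\RR$, for $I \in \Dy_N$, such that, if
\[
\Lambda^*(x) = \max_{I \ni x} \Lambda_I(\RR), \qquad m(I,s) = \int_\RR \frac{d\Lambda_I(s')}{1+|I| \, |s-s'|},
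\]
then the following hold.
\begin{enumerate}
\item\label{en:m_basic} $\Lambda_I \geq \Lambda_{I'}$ if $I \subseteq I'$; $\Lambda_I \neq 0$ if $|E \cap I|>0$; and $\int_\RR \Lambda^* \leq |E|/4$.
\item\label{en:m_dens} Let $J \in \Dy$, $s \in \RR$, $K \geq 1$ and $t>0$. The set of the $x \in E$ for which some $I \in \Dy_N$ satisfies
\[
x \in I \subseteq J, \qquad |u(x)-s| \, |I| \leq K, \qquad m(I,s) \leq t
\]
has measure $\lesssim K^2 t \log^2(2+1/t) \, |J|$.
\end{enumerate}
\end{lem}

We record some immediate properties of $m$. By \ref{en:m_basic}, $m(I,s)$ does not decrease as $I$ shrinks. By its definition,
\begin{equation}\label{eq:m}
\begin{gathered}
m(I,s') \leq (1+|I| \, |s-s'|) \, m(I,s), \\
\Lambda_I\bigl([s-K/|I|,s+K/|I|]\bigr) \leq (1+K) \, m(I,s).
\end{gathered}
\end{equation}

\begin{proof}
A \emph{tile} is a pair $(I,\omega) \in \Dy_N \times \Dy$ with $|\omega|=1/|I|$. Its density is $d(I,\omega) = |E \cap I \cap u^{-1}(\omega)|/|I|$. Write $(I,\omega) \leq (I',\omega')$ if $I \subseteq I'$ and $\omega \supseteq \omega'$. For $j \geq 1$, let $\mathcal{U}_j$ be the set of the maximal tiles among those of density greater than $2^{-j}$. Incomparable tiles give disjoint rectangles $I \times \omega$, so $\sum_{(I,\omega) \in \mathcal{U}_j} |I| \leq 2^j|E|$. Let $\delta_\omega$ be the unit mass at the centre of $\omega$, and define
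\[
\Lambda_I = \frac{1}{8} \sum_{j \geq 1} \frac{2^{-j}}{j^2} \sum_{(I',\omega') \in \mathcal{U}_j,\ I' \supseteq I} \delta_{\omega'} .
\]
If $2^{-j}<d(I,\omega) \leq 2^{1-j}$, then $(I,\omega)$ lies below an element of $\mathcal{U}_j$, so $\Lambda_I(\omega) \geq 2^{-j}/(8j^2)$. Part \ref{en:m_basic} is now clear. Distinguishing whether or not $2^{-j} \leq t$, we also find that
\begin{equation}\label{eq:domination}
\Lambda_I(\omega) \leq t \quad\Longrightarrow\quad d(I,\omega) \lesssim t \log^2(2+1/t).
\end{equation}

For \ref{en:m_dens}, let $\Tr = \{I \in \Dy_N \tc I \subseteq J, \ m(I,s) \leq t\}$. Consider the intervals $Q \notin \Tr$ with $\hat Q \in \Tr$. By the monotonicity of $m$, they form a partition of $\bigcup \Tr$ and contain no element of $\Tr$. So, if a point $x$ of the set in question lies in such a $Q$, then its interval $I$ contains $\hat Q$, and $|u(x)-s| \leq K/|\hat Q|$. This confines $u(x)$ to $O(K)$ dyadic intervals $\omega$ of length $1/|\hat Q|$, each of which has $\Lambda_{\hat Q}(\omega) \leq 3Kt$ by \eqref{eq:m}. Apply \eqref{eq:domination} and sum over $Q$.
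\end{proof}

Let $E'$ be the set of the $x \in E$ such that $\Lambda^*(x) \leq 1$ and $\Lambda_I \neq 0$ for all $I \in \Dy_N$ containing $x$. Then $|E'| \geq 3|E|/4$. For $x \in E'$ and $j \geq 1$, let
\[
\Cl_j(x) = \{ I \in \Dy_N \tc x \in I, \ 2^{-j}<m(I,u(x)) \leq 2^{1-j} \}.
\]
The intervals in $\Cl_j(x)$ have consecutive dyadic lengths. We have
\[
\chi_{E'}(x) \, Tf(z) = \sum_{j \geq 1} T_j f(z), \qquad T_j f(z) = \chi_{E'}(x) \sum_{I \in \Cl_j(x)} \Delta_I f(z) \, a_I(x).
\]
We now fix $j$, put $\delta=2^{-j}$, and decompose $T_j$ further. When $\Cl_j(x)$ is nonempty, $I(x)$ denotes its largest element.

For a pair $\tau=(I_\tau,s_\tau) \in \Dy_N \times \RR$, let $W_\tau$ be the closed interval with centre $s_\tau$ and radius $2/(\delta|I_\tau|)$. Call $\tau$ a \emph{candidate} if
\[
\Lambda_{I_\tau}(\RR) \leq 1, \qquad \Lambda_{I_\tau}(W_\tau) \geq \delta/2 .
\]
Each pair $(I(x),u(x))$ is a candidate, because the complement of its interval $W$ contributes at most $\delta/2$ to $m(I(x),u(x))$. Going through the intervals in order of decreasing length, we select candidates for as long as we can keep the rectangles $I_\tau \times W_\tau$ pairwise disjoint. Only finitely many are selected, and from now on $\tau$ ranges over these.

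By looking at the smallest $I_\tau$ containing a given point, we see that
\begin{equation}\label{eq:count}
\sum_\tau \chi_{I_\tau} \leq 2/\delta .
\end{equation}
By the selection rule, the set $\{x \in E' \tc \Cl_j(x) \neq \emptyset\}$ can be partitioned into measurable sets $E_\tau$ such that
\begin{equation}\label{eq:assigned}
I(x) \subseteq I_\tau, \qquad |u(x)-s_\tau| \, |I(x)| \leq 4/\delta \qquad (x \in E_\tau).
\end{equation}
The \emph{tree} of $\tau$ is
\[
\Tr_\tau = \{ I \in \Dy_N \tc I \subseteq I_\tau, \ |I| \leq \delta|I_\tau|/4, \ m(I,s_\tau) \leq 4\delta \}.
\]

Let $\theta \in (0,1]$ be a parameter. Call $I \in \Cl_j(x)$ \emph{deep} for $x$ if $|I| \leq \theta\delta|I(x)|/4$, and \emph{shallow} otherwise. If $x \in E_\tau$ and $I$ is deep for $x$, then, by \eqref{eq:assigned} and \eqref{eq:m},
\begin{equation}\label{eq:deep}
|u(x)-s_\tau| \, |I| \leq \theta, \qquad I \in \Tr_\tau .
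\end{equation}
Let $E_\tau^\circ$ be the set of the $x \in E_\tau$ that have a deep interval. Then
\begin{equation}\label{eq:treedensity}
\av{\chi_{E_\tau^\circ}}_J \lesssim j^2\delta \qquad (J \in \Tr_\tau).
\end{equation}
Indeed, for $x \in E_\tau^\circ \cap J$, the smaller of $J$ and a deep interval of $x$ satisfies the conditions of Lemma \ref{lem:measures}\ref{en:m_dens} with $s=s_\tau$, $K=1$ and $t=4\delta$.

For $F=Pf$ we write
\begin{equation}\label{eq:split}
T_j F = \sum_l U_l F + VF + V'F.
\end{equation}
Here $U_l F$ is the term of $T_j F$ with $|I|=2^{-l}|I(x)|$, if that interval is in $\Cl_j(x)$ and is shallow, and is zero otherwise. So $l$ takes $O(j+\log(1/\theta))$ values. Next,
\[
VF(z) = \sum_{I \text{ deep for } x} \Delta_I^{s_\tau} F(z) \, a_I(x) \qquad (x \in E_\tau),
\]
with $VF=0$ elsewhere, and $V'F$ is the remainder. By the fundamental theorem of calculus and Minkowski's inequality,
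\[
\|(\Delta_I F-\Delta_I^{s_\tau}F)(x,\cdot)\|_2 \leq |u(x)-s_\tau| \, |I| \, \av{(\partial_y F)^\flat}_I \lesssim |u(x)-s_\tau| \, |I| \, Mf^\flat(x).
\]
Summing the geometric series over the deep intervals, we get
\begin{equation}\label{eq:remainder}
\|V'F\|_2 \lesssim \theta \|f\|_2 .
\end{equation}

We shall estimate $VF$ along lines of slope $s_\tau$. For a function $\phi$ on $\RR^2$, write $\phi_{\tau,b}(x) = \chi_{I_\tau}(x) \, \phi(x,s_\tau x+b)$. If $c_I = \av{F_{\tau,b} h_I}_I$, then, for $x \in E_\tau$,
\begin{equation}\label{eq:online}
VF(x,s_\tau x+b) = \sum_{I \text{ deep for } x} c_I a_I(x).
\end{equation}
By \eqref{eq:deep}, this is a truncated sum over $\Tr_\tau$, of the kind considered in Lemma \ref{lem:weighted}\ref{en:w_max}. Note also that, by \eqref{eq:count},
\begin{equation}\label{eq:fubini}
\sum_\tau \int_\RR \int_\RR \phi_{\tau,b}(x) \,dx \,db \leq \frac{2}{\delta} \int_{\RR^2} \phi \qquad (\phi \geq 0).
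\end{equation}

\begin{lem}\label{lem:decay}
For all $j \geq 1$, we have $\|T_j Pf\|_2 \lesssim 2^{-j/13} \|f\|_2$.
\end{lem}
\begin{proof}
We use \eqref{eq:split} with $\theta=\delta$ and $F=Pf$.

Fix $l$. Let $Z$ be the set of the $x$ at which the term $U_l F$ is present, equipped with Lebesgue measure. Let $I_x$ be the corresponding interval, and let $s_x=u(x)$. Condition \eqref{eq:carl1} is obvious. If $|u(x)-s| \, |I_x| \leq K$, then $m(I_x,s) \leq 4K\delta$ by \eqref{eq:m}. So Lemma \ref{lem:measures}\ref{en:m_dens} yields \eqref{eq:carl2} with $\beta \lesssim j^2\delta$, and Lemma \ref{lem:gain} gives $\|U_l F\|_2 \lesssim (j^2\delta)^{1/12} \|f\|_2$.

As for $VF$, let $\Qu_\tau$ be the set of the $Q \notin \Tr_\tau$ with $\hat Q \in \Tr_\tau$. These intervals form a partition of $\bigcup \Tr_\tau$, and each $h_I$ with $I \in \Tr_\tau$ is constant on them. By Bessel's inequality,
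\[
\sum_{I \in \Tr_\tau} |I| \, |c_I|^2 \leq \sum_{Q \in \Qu_\tau} |Q| \, |\av{F_{\tau,b}}_Q|^2.
\]
Hence, by \eqref{eq:online}, \eqref{eq:treedensity} and Lemma \ref{lem:weighted}\ref{en:w_max},
\begin{equation}\label{eq:bottoms}
\|VF\|_2^2 \lesssim j^2 \sum_\tau \sum_{Q \in \Qu_\tau} \delta|Q| \int_\RR |\av{F_{\tau,b}}_Q|^2 \,db .
\end{equation}
We apply Lemma \ref{lem:gain} to the set of the pairs $\zeta=(\tau,Q)$ with $Q \in \Qu_\tau$, taking $I_\zeta=Q$, $s_\zeta=s_\tau$ and $\mu\{\zeta\} = \delta|Q|/2$. Condition \eqref{eq:carl1} follows from \eqref{eq:count}.

To check \eqref{eq:carl2}, fix $x$, $s$ and $K$, and consider all pairs $(\tau,Q)$ with $x \in Q$ and $|s_\tau-s| \, |Q| \leq K$. Each $\tau$ occurs at most once. Let $(\tau_0,Q_0)$ be such a pair with $|Q_0|$ minimal, and let $I=\hat Q_0$. For each of the pairs, we have $I \subseteq \hat Q \in \Tr_\tau$. Thus $W_\tau$ has radius at most $1/|I|$, and $\Lambda_I(W_\tau) \geq \delta/2$. Moreover $|s_\tau-s_{\tau_0}| \leq 4K/|I|$. The intervals $W_\tau$ are therefore disjoint subsets of $[s_{\tau_0}-5K/|I|,s_{\tau_0}+5K/|I|]$, whose $\Lambda_I$-measure is at most $24K\delta$ by \eqref{eq:m}. So there are at most $48K$ pairs. Integrating over $x \in J$, we obtain \eqref{eq:carl2} with $\beta=24\delta$.

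From \eqref{eq:bottoms} we conclude that $\|VF\|_2 \lesssim j\delta^{1/12}\|f\|_2$. The lemma follows by adding these bounds and \eqref{eq:remainder}.
\end{proof}

\begin{lem}\label{lem:local}
If $(G,H)$ is $\sigma$-separated and $2^{-j} \geq \sigma^{13}$, then, for all $\epsilon>0$,
\[
\|\chi_G T_j P(\chi_H f)\|_2 \lesssim \sigma^{1/2-\epsilon} \|f\|_2 .
\]
\end{lem}
\begin{proof}
We use \eqref{eq:split} with $\theta=\sigma$ and $F=P(\chi_H f)$. Since $j \lesssim \log(1/\sigma)$, powers of $j$ are harmless, as is the number of values of $l$. The term $V'F$ is covered by \eqref{eq:remainder}. Let $w=\Phi*\chi_H$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
|F| \lesssim w^{1-1/r} (\Phi*|f|^r)^{1/r} \qquad (1 \leq r \leq 2).
\end{equation}

We start with $VF$. Fix $\tau$ and $b$. Call $I \in \Tr_\tau$ \emph{good} if $\av{w_{\tau,b}}_I \leq 4\sigma$, and \emph{bad} otherwise, and split the sum \eqref{eq:online} accordingly. We apply Lemma \ref{lem:weighted} to the good intervals, first part \ref{en:w_max} with \eqref{eq:treedensity}, and then part \ref{en:w_dual} with \eqref{eq:holder} for $r=2$. This shows that the square of the good sum has integral over $E_\tau$ at most a constant times
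\[
j^2\delta \sum_{I \text{ good}} |I| \, |c_I|^2 \lesssim j^2\delta\sigma \int_\RR (\Phi*|f|^2)_{\tau,b} .
\]

The bad sum matters only on the set $Y$ of the $x \in E_\tau$ that have a bad deep interval and satisfy $(x,s_\tau x+b) \in G$. Let $J \in \Tr_\tau$ be bad and $x \in Y \cap J$. Let $I$ be the smaller of $J$ and a bad deep interval of $x$. Then $I$ is bad and $|u(x)-s_\tau| \, |I| \leq 1$, so $A_I w(x,s_\tau x+b)>\sigma$ by \eqref{eq:peetre}. Thus $Y \cap J \subseteq X(J,s_\tau,b)$, and $\av{\chi_Y}_J \leq \sigma^{100}$. By Lemma \ref{lem:weighted}\ref{en:w_max} and Bessel's inequality, the square of the bad sum has integral over $Y$ at most a constant times $\sigma^{100} \int_\RR |F_{\tau,b}|^2$. Integrating in $b$, summing in $\tau$ and using \eqref{eq:fubini}, we arrive at
\[
\|\chi_G VF\|_2^2 \lesssim (j^2\sigma+\sigma^{100}\delta^{-1}) \|f\|_2^2 .
\]

We turn to $U_l F$, and write $I_x$ for the interval that occurs in it at $x$. At the points $z$ where $A_{I_x}w(z) \leq \sigma$, \eqref{eq:holder} and H\"older's inequality give
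\[
|U_l F(z)| \lesssim \sigma^{1-1/r} \bigl(A_{I_x}(\Phi*|f|^r)(z)\bigr)^{1/r}.
\]
Let $r<2$. By \eqref{eq:minkowski} with exponent $2/r$, the $L^2$ norm in $y$ of the right-hand side is at most $\sigma^{1-1/r} (M((f^\flat)^r)(x))^{1/r}$. So these points contribute $O(\sigma^{1-1/r}\|f\|_2)$ to $\|\chi_G U_l F\|_2$, and $r$ can be taken arbitrarily close to $2$.

It remains to consider the points $z \in G$ where $A_{I_x}w(z)>\sigma$. Fix $\tau$ and $b$ again, and let $Y'$ be the set of the $x \in E_\tau$ for which $(x,s_\tau x+b)$ is such a point. Put $\phi=(\Phi*|f|)_{\tau,b}$. By \eqref{eq:assigned} and \eqref{eq:peetre},
\[
|U_l F(x,s_\tau x+b)| \lesssim \delta^{-2} \av{\phi}_{I_x} \qquad (x \in Y').
\]
If $x \in Y'$ and $\av{\phi}_{I_x}>t$, then $I_x$ is contained in a maximal dyadic interval $J$ with $\av{\phi}_J>t$. Since $4/\delta \leq \sigma^{-100}$, we then have $x \in X(J,s_\tau,b)$. Therefore
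\[
|\{x \in Y' \tc \av{\phi}_{I_x}>t\}| \leq \sigma^{100} |\{M\phi>t\}|,
\]
whence $\int_{Y'} \av{\phi}_{I_x}^2 \,dx \lesssim \sigma^{100}\|\phi\|_2^2$. By \eqref{eq:fubini}, the remaining points contribute $O(\delta^{-5}\sigma^{100}\|f\|_2^2)$ to $\|\chi_G U_l F\|_2^2$. As $\delta \geq \sigma^{13}$, this completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:annulus}]
We identify subsets of $\RR$ with the corresponding vertical strips. Let $(G,H)$ be $\sigma$-separated. Lemma \ref{lem:local} for $2^{-j} \geq \sigma^{13}$ and Lemma \ref{lem:decay} for the other $j$ give
\begin{equation}\label{eq:major}
\|\chi_{E'} \chi_G TP(\chi_H f)\|_2 \lesssim \sigma^{1/2-\epsilon}\|f\|_2 .
\end{equation}
Note that $E'$ does not depend on $G$, $H$ or $f$.

To remove $E'$, let $B \subseteq \RR$ satisfy $0<|B|<\infty$, and set $\rho=\min\{|B|/|E|,|E|/|B|\}$. We claim that there is $E'' \subseteq E'$ with $|E''| \geq |E|/2$ such that
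\begin{equation}\label{eq:restricted}
\|\chi_{E''} TPf\|_2 \lesssim \rho^{1/26}|B|^{1/2} \qquad \text{whenever } f^\flat \leq \chi_B .
\end{equation}
If $|B| \geq |E|/8$, take $E''=E'$. The function $T_j Pf$ depends only on the restriction of $f$ to $\{\Lambda^*>2^{-j}\}$, a set of measure at most $2^j|E|$. So Lemma \ref{lem:decay} bounds the left-hand side of \eqref{eq:restricted} by a constant times
\[
\sum_{j \geq 1} 2^{-j/13} \min\{|B|,2^j|E|\}^{1/2} \lesssim (|E|/|B|)^{1/26}|B|^{1/2}.
\]
If $|B|<|E|/8$, let $\sigma_0=4|B|/|E|$ and $O=\{M\chi_B>\sigma_0\}$, so $|O| \leq |E|/4$. The pair $((\RR \setminus O) \times \RR, B \times \RR)$ is $\sigma_0$-separated, because all its sets $X(J,s,b)$ are empty. Thus \eqref{eq:major} for this pair gives \eqref{eq:restricted} with $E''=E' \setminus O$.

Let $Lf=\chi_G TP(\chi_H f)$ and $\kappa \in (0,1)$. A geometric mean of \eqref{eq:major} and \eqref{eq:restricted} yields, for $f^\flat \leq \chi_B$,
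\[
\|\chi_{E''} Lf\|_2 \lesssim \sigma^{(1-\kappa)(1/2-\epsilon)} \rho^{\kappa/26} |B|^{1/2}.
\]
Taking $E=\{(Lf)^\flat>t\}$, we obtain
\[
t \, |\{(Lf)^\flat>t\}|^{1/p} \lesssim \sigma^{(1-\kappa)(1/2-\epsilon)} |B|^{1/p} \qquad \text{for } \frac{1}{p} = \frac{1}{2} \pm \frac{\kappa}{26}.
\]
Every $f$ can be written as $g(x) f_0(x,y)$ with $f_0^\flat=1$. For fixed $f_0$, we apply the Marcinkiewicz theorem for restricted weak types \cite[Chapter V]{SW} to the sublinear operator $g \mapsto (L(gf_0))^\flat$. This gives $\|Lf\|_2 \lesssim \sigma^{(1-\kappa)(1/2-\epsilon)}\|f\|_2$, and $\kappa$ and $\epsilon$ are arbitrarily small. The same interpolation, based on \eqref{eq:restricted} alone, gives $\|TPf\|_2 \lesssim \|f\|_2$.
\end{proof}

\section{The square function approach}\label{s:square}

We now produce separated pairs. For $H \subseteq \RR^2$, let
\[
\Theta_H = M_y(S_u\chi_H+\chi_H).
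\]
The essential feature of the following result is that $\Theta_H$ does not refer to any particular frequency.

\begin{prp}\label{prp:separated}
For every $\epsilon \in (0,1)$ there is $\lambda_0>0$, depending only on $\epsilon$, such that, if $0<\lambda \leq \lambda_0$ and $G \subseteq \{\Theta_H \leq \lambda\}$, then $(G,H)$ is $\lambda^{1-\epsilon}$-separated.
\end{prp}
\begin{proof}
Let $\sigma=\lambda^{1-\epsilon}$ and $w=\Phi*\chi_H$. Since $\Delta_I$ commutes with convolutions in $y$, Minkowski's inequality gives $S_u w \leq \Phi*S_u\chi_H$. Hence
\begin{equation}\label{eq:small}
w(z) \leq \lambda, \qquad S_u w(z) \leq \lambda \qquad (z \in G).
\end{equation}
Also $|\partial_y w| \leq \|\Phi'\|_1 \leq 1$.

Fix $J,s,b$ and let $g(x)=w(x,sx+b)$. Let $x \in X(J,s,b)$ and $z=(x,sx+b)$, and let $I$ satisfy \eqref{eq:witness}. Let $n$ be the least integer with $2^{-n}\sigma^{-100} \leq \lambda$, so $n \lesssim \log(1/\lambda)$. Let $I_0$ be the dyadic interval of length $2^{-n}|I|$ containing $x$. Passing from an interval $I' \ni x$ to its child changes $A_{I'}w(z)$ by $\pm\Delta_{I'}w(z)$. So, by \eqref{eq:small} and the Cauchy--Schwarz inequality,
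\[
A_{I_0}w(z) \geq \sigma-\sqrt{n}\,\lambda .
\]
Over a dyadic interval $I'$ with $x \in I' \subseteq I_0$, the lines through $z$ with slopes $s$ and $u(x)$ are at vertical distance at most $\lambda|I'|/|I_0|$. Therefore
\[
|\av{g}_{I_0}-A_{I_0}w(z)| \leq \lambda, \qquad |\av{gh_{I'}}_{I'}-\Delta_{I'}w(z)| \leq \lambda|I'|/|I_0| .
\]
If $\lambda_0$ is small enough, it follows from this and \eqref{eq:small} that
\[
g(x) \leq \lambda, \qquad \av{g}_{I_0} \geq \sigma/2, \qquad \sum_{I' \tc x \in I' \subseteq I_0} \av{gh_{I'}}_{I'}^2 \leq (3\lambda)^2 .
\]
Lemma \ref{lem:descent}, with $\sigma/2$ and $3\lambda$ in place of $\sigma$ and $\lambda$, now gives
\[
|X(J,s,b)| \lesssim \exp(-\lambda^{-\epsilon}/12) \, |J|.
\]
For small $\lambda_0$, this implies $|X(J,s,b)| \leq \sigma^{100}|J|$.
\end{proof}

\begin{cor}\label{cor:twoweight}
Let $\epsilon \in (0,1/2)$, $\lambda>0$ and $G \subseteq \{\Theta_H \leq \lambda\}$. Then, for every model operator $T$ and every $k \in \ZZ$,
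\[
\|TP_k f\|_2 \lesssim \|f\|_2, \qquad \|\chi_G TP_k(\chi_H f)\|_2 \lesssim \lambda^{1/2-\epsilon}\|f\|_2 .
\]
\end{cor}
\begin{proof}
The substitution $f \mapsto f(x,2^{-k}y)$ turns $P_k$ into $P$ and $u$ into $2^k u$. It preserves the class of model operators and the hypothesis on $G$ and $H$. So we may assume $k=0$. For small $\lambda$, combine Propositions \ref{prp:annulus} and \ref{prp:separated}. For the other values of $\lambda$, the second estimate follows from the first.
\end{proof}

\begin{prp}\label{prp:bootstrap}
Let $q \in (1,2]$, and assume that $S_u$ is bounded on $L^q(\RR^2)$ uniformly in $u$. Then \eqref{eq:Rbd} holds for all model operators whenever
\[
\frac{1}{2} \leq \frac{1}{p} < \frac{1}{2}+\frac{1}{2q}.
\]
\end{prp}
\begin{proof}
For a sequence $\mathbf{f}=(f_k)_k$, let
\[
|\mathbf{f}| = \Bigl(\sum_k |f_k|^2\Bigr)^{1/2}, \qquad \mathbf{T}\mathbf{f} = \Bigl(\sum_k |TP_k f_k|^2\Bigr)^{1/2}.
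\]
For $p=2$, \eqref{eq:Rbd} is immediate from Corollary \ref{cor:twoweight}.

Assume that $|\mathbf{f}| \leq \chi_H$ with $0<|H|<\infty$. Let $t>0$ and $G_0=\{\mathbf{T}\mathbf{f}>t\}$. This set has finite measure, and we may suppose $|G_0|>0$. By hypothesis, $\|\Theta_H\|_q \lesssim |H|^{1/q}$. So, if $\lambda=C(|H|/|G_0|)^{1/q}$ with $C$ sufficiently large, then $G=G_0 \cap \{\Theta_H \leq \lambda\}$ has measure at least $|G_0|/2$. By Corollary \ref{cor:twoweight},
\[
t^2|G_0| \lesssim \sum_k \|\chi_G TP_k(\chi_H f_k)\|_2^2 \lesssim \lambda^{1-2\epsilon} \sum_k \|f_k\|_2^2 \lesssim (|H|/|G_0|)^{(1-2\epsilon)/q} \, |H| .
\]
In other words,
\[
t \, |\{\mathbf{T}\mathbf{f}>t\}|^{1/p_0} \lesssim |H|^{1/p_0}, \qquad \frac{1}{p_0} = \frac{1}{2}+\frac{1-2\epsilon}{2q}.
\]
Interpolating this restricted weak type estimate with the $L^2$ bound, as at the end of Section \ref{s:annulus}, we obtain \eqref{eq:Rbd} for $p_0<p \leq 2$. As $\epsilon$ is arbitrary, we are done.
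\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:model}]
Let $\mathcal{I}$ be the set of the $p \in (1,2]$ for which all model operators are uniformly bounded on $L^p$. By Corollary \ref{cor:twoweight}, \eqref{eq:Rbd} holds for $p=2$, so $2 \in \mathcal{I}$.

If $q \in \mathcal{I}$, then $S_u$ is bounded on $L^q$ uniformly in $u$, by monotone convergence as in Section \ref{s:model}. Proposition \ref{prp:bootstrap} then shows that $\mathcal{I}$ contains every $p \leq 2$ with $1-1/p>(1-1/q)/2$. By induction, $\mathcal{I}$ contains every $p \leq 2$ with $1-1/p>2^{-n}$, for all $n \geq 2$. Hence $\mathcal{I}=(1,2]$.
\end{proof}

\end{document}
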